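\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\subjclass[2020]{Primary 42A16, 42A20; Secondary 42B05, 11K38.}
\keywords{Fourier coefficients, Uniform convergence, Choice of signs, Discrepancy}

\title[Equality in the Kahane--Katznelson--de Leeuw theorem]{Equality in the Kahane--Katznelson--de Leeuw theorem and uniform convergence of Fourier series}
\author{Claude}
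\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $|a_n|\le\rho_n$, where $(\rho_n)$ is non-increasing and square summable, then the series
$$\sum_{n\ge1}\pm a_ne^{2\pi inx}$$
converges uniformly for some choice of signs. This answers a question going back to Salem and Zygmund. We then show that the inequality $|\widehat f(n)|\ge|a_n|$ in the Kahane--Katznelson--de Leeuw theorem can be made an equality outside a set of density zero, for every $a\in\ell^2(\Z^d)$. Both results are best possible. Finally, we obtain a version for moduli of smoothness.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Continuous functions with prescribed moduli of coefficients}
Which sequences are the moduli of the Fourier coefficients of a continuous function? If one asks only for a majorant, Parseval's identity is the sole obstruction.

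\begin{theorem}[\cite{kkdl}]\label{th:kkdl}
For every $a\in\ell^2(\Z^d)$ there is $g\in C(\T^d)$ with $\norm{g}_\infty\lesssim\norm{a}_2$ and $|\widehat g(n)|\ge|a_n|$ for all $n$.
\end{theorem}

This theorem was extended to analytic functions by Kislyakov \cite{kis}, to general systems by Nazarov \cite{naz}, and to moduli of smoothness by Saucedo and Tikhonov \cite{ST}. Equality cannot be required in general, since a bounded function with a lacunary Fourier series has summable coefficients. The classical positive result on equality is due to Salem. We write $e_n(x)=e^{2\pi i\langle n,x\rangle}$.

\begin{theorem}[Salem, see \protect{\cite[Ch.~V, \S10]{zyg}}]\label{th:salem}
Let $(\rho_n)_{n\ge1}$ be positive, decreasing and square summable, and let $(1/\rho_n)$ be concave. Then there are complex numbers $\zeta_n$ with $|\zeta_n|=1$ such that $\sum\zeta_n\rho_ne_n$ converges uniformly.
\end{theorem}

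The question whether the $\zeta_n$ can be taken to be $\pm1$ goes back to Salem and Zygmund; see \cite{SZ,zyg}. To see the difficulty, consider
$$\rho_n=n^{-1/2}\log^{-\beta}(n+1),\qquad \beta>\tfrac12 .$$
Random signs give a bounded function only when $\beta>1$, see \cite[Chs.~7, 8]{kah}. On a single dyadic block one can do better than random signs, using the Rudin--Shapiro polynomials or, for arbitrary bounded coefficients, the theorem of Spencer \cite{spe} and Gluskin \cite{glu}. But adding up the uniform norms of the blocks again requires $\beta>1$. No improvement of the estimate for one block can change this, because for $\beta\le1$ even the $L^2$ norms of the blocks are not summable. As far as we know, the range $\frac12<\beta\le1$ has remained open.

Our first main result answers the question. It needs no concavity, and only a majorant of the coefficients has to be monotone.

\begin{theorem}\label{th:signs}
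Let $(\rho_n)_{n\ge1}$ be positive and non-increasing. The following are equivalent:
\begin{enumerate}
\item $\sum\rho_n^2<\infty$;
\item whenever $a_n\in\mathbb C$ and $|a_n|\le\rho_n$, there are $\eps_n=\pm1$ such that $\sum_{n\ge1}\eps_na_ne_n$ converges uniformly;
\item whenever $0\le a_n\le\rho_n$ and $\sum a_n^2<\infty$, there is $f\in H^\infty(\T)$ with $|\widehat f(n)|=a_n$ for all $n\ge1$.
\end{enumerate}
If these conditions hold, the signs in \textnormal{(2)} can be chosen so that
\begin{equation}\label{eq:tails}
\Big\|\sum_{n\ge N}\eps_na_ne_n\Big\|_\infty\lesssim\Big(\sum_{n\ge N}\rho_n^2\Big)^{1/2},\qquad N\in\N .
\end{equation}
\end{theorem}

In particular, if $r_n\searrow0$ and $\sum r_n^2<\infty$, then for any phases $\theta_n$ one of the series $\sum\pm r_n\cos(nx+\theta_n)$ converges uniformly.

The positive part of Theorem \ref{th:signs} comes from an inequality which holds in every dimension.

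\begin{definition}
Let $Q_0=\{0\}$ and $Q_k=\{n\in\Z^d:2^{k-1}\le|n|<2^k\}$ for $k\ge1$, where $|n|$ is the Euclidean norm.
\begin{itemize}
\item[$(i)$] For a complex sequence $a$ on $\Z^d$ we set
$$\norm{a}_*=\Big(\sum_{k\ge0}|Q_k|\max_{n\in Q_k}|a_n|^2\Big)^{1/2}\ge\norm{a}_2 .$$
\item[$(ii)$] Fix an enumeration of $\Z^d$ in which $|n|$ does not decrease. We denote by $U$ the Banach space of functions whose Fourier series converge uniformly in this order. The norm $\norm{f}_U$ is the supremum of the uniform norms of the partial sums.
\end{itemize}
\end{definition}

\begin{theorem}\label{th:main}
Let $\norm{a}_*<\infty$ and $\lambda\ge1$. Then there are $\eps_n=\pm1$ such that $f=\sum_{n\in\Z^d}\eps_na_ne_n$ belongs to $U$ and
\begin{equation}\label{eq:main}
\norm{f}_U\lesssim\lambda\norm{a}_2+e^{-\lambda^2}\norm{a}_* .
\end{equation}
In particular, the signs can be chosen so that $\norm{f}_U\lesssim\norm{a}_*$.
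\end{theorem}

\begin{remark}
\textnormal{(1)} The factor $\lambda$ in \eqref{eq:main} cannot be replaced by $o(\lambda)$. Indeed, let $a$ be the indicator of $\{(2^j,0,\dots,0):0\le j<q\}$ and $\lambda^2=dq$. The right-hand side is of order $q$, and $\norm{f}_\infty\gtrsim q$ for all signs by Sidon's theorem.

\textnormal{(2)} Let $(\rho_n)$ be positive, non-increasing and square summable. A uniformly convergent choice of signs exists as soon as
$$\sum_{n\ge1}|a_n|^2\log^{1+\eta}\Big(e+\frac{|a_n|}{\rho_n}\Big)<\infty\quad\text{for some }\eta>0 .$$
To see this, apply \eqref{eq:main} with $\lambda^2=2^{i+2}$ to the part of $a$ on which the logarithm lies in $[2^i,2^{i+1})$, and sum over $i\ge0$ by the Cauchy--Schwarz inequality. The choice $\rho_n=1/n$ covers the Paley--Zygmund condition $\sum|a_n|^2\log^{1+\eta}n<\infty$ for random signs.
\end{remark}

\subsection{Equality in the Kahane--Katznelson--de Leeuw theorem}
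We return to arbitrary square summable sequences. Kulikov, Saucedo and Tikhonov \cite{KST} asked whether equality in Theorem \ref{th:kkdl} can be achieved for many $n$. They settled the case in which $a$ is supported on the powers of $2$ and the exceptional frequencies lie in prescribed intervals around them. Our second main result applies to every $a\in\ell^2$. A set $E\subset\Z^d$ has \emph{density zero} if $|\{n\in E:|n|\le N\}|=o(N^d)$.

\begin{theorem}\label{th:equality}
\textnormal{(1)} For every $a\in\ell^2(\Z^d)$ there are $f\in C(\T^d)$ with $\norm{f}_\infty\lesssim\norm{a}_2$ and a set $E$ of density zero such that
$$\widehat f(n)=\pm a_n\quad(n\notin E),\qquad\quad|\widehat f(n)|\ge|a_n|\quad(n\in E).$$
More precisely, let $g\in C(\T^d)$ satisfy $|\widehat g(n)|\ge|a_n|$ for all $n$. Then these two relations can be achieved with $\spec(f)\subset\spec(g)$, $f-g\in U$, and $\norm{f-g}_U$ arbitrarily small.

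\textnormal{(2)} Let $0<\delta(N)\to0$. Then there is $a\in\ell^2(\Z)$ such that every $f\in L^\infty(\T)$ satisfies
$$\big|\{|n|\le N:|\widehat f(n)|\ne|a_n|\}\big|>\delta(N)N\quad\text{for infinitely many }N .$$
\end{theorem}

Thus density zero cannot be replaced by any rate of decay of the density. The precise form of (1) shows that the same strengthening holds for the analytic versions of Theorem \ref{th:kkdl} proved in \cite{kis}.

Let us describe the proof of Theorem \ref{th:main}. We choose the signs from low to high frequencies and keep $\int(1-|F|^2)^{-p}$ bounded, where $F$ is the normalized sum constructed so far. This bound forces the set where $|F|$ is close to $1$ to be small. On such a set, partial coloring makes the next group of terms much smaller than its $L^2$ norm. The logarithm of the integral then grows only by a multiple of the \emph{square} of the size of that group.

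Several of the ingredients are known. Damping each new term where the previous sum is large is a familiar idea, see, e.g., Fournier \cite{fou}; here it has to be achieved by signs alone. A potential of the same shape was used by Bansal and Spencer \cite{BS} for online balancing. Discrepancy methods were applied to rearrangements of Fourier series in \cite{kon} and to flat Littlewood polynomials in \cite{flat}.

We write $F\lesssim G$ if $F\le CG$, where $C$ depends only on $d$ (in Section \ref{sec:smooth}, on $r$ and $l$), and $F\approx G$ if $F\lesssim G\lesssim F$. A trigonometric polynomial has \emph{degree at most $R$} if its spectrum lies in $\{|n|\le R\}$. By Bernstein's inequality, such a polynomial $T$ has Lipschitz constant at most $2\pi R\norm{T}_\infty$. On $\T$, we denote by $V_N$ the de la Vall\'ee-Poussin operator. Its multiplier equals $1$ for $|n|\le N$ and $0$ for $|n|\ge2N$, and its norm on $L^1$ and $L^\infty$ is at most $3$.

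\medskip

\section{Auxiliary results}

Let $\gamma$ denote the standard Gaussian measure on a Euclidean space. We use the \v Sid\'ak--Khatri inequality $\gamma(K\cap S)\ge\gamma(K)\gamma(S)$, valid for a symmetric convex set $K$ and a symmetric strip $S=\{x:|\langle v,x\rangle|\le t\}$ (see \cite[Section 2]{RR}). We also use the following partial coloring theorem of Reis and Rothvoss.

\begin{lemma}[\protect{\cite[Theorem 6]{RR}}]\label{lem:RR}
There is an absolute constant $C_0$ with the following property. Let $K\subset\R^m$ be closed, convex and symmetric with $\gamma(K)\ge e^{-2m}$. Let $H$ be a subspace with $\dim H\ge3m/4$, and let $y\in[-1,1]^m$. Then there is $x\in C_0K\cap H$ such that $x+y\in[-1,1]^m$ and at least $m/2$ coordinates of $x+y$ equal $\pm1$.
\end{lemma}

The usual iteration gives a form of Spencer's theorem in which the first constraints are satisfied more accurately than the later ones.

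\begin{lemma}\label{lem:spencer}
Let $1\le m\le M$. Let $v_1,v_2,\dots$ be a finite list of vectors in $[-1,1]^m$, where $v_i$ has at most $s_i$ non-zero coordinates. Let $\mathcal N$ be a seminorm on $\R^m$ such that
\begin{equation}\label{eq:seminorm}
\gamma\big\{x\in\R^S:\mathcal N(x)\le2\sqrt{|S|}\big\}\ge\tfrac12\quad\text{for all non-empty }S\subset\{1,\dots,m\}.
\end{equation}
Then there is $\eps\in\{\pm1\}^m$ with $\mathcal N(\eps)\lesssim\sqrt M$ and
\begin{equation}\label{eq:spencer}
|\langle v_i,\eps\rangle|\lesssim\min\Big(\sqrt i,\ (s_iM)^{1/4}\sqrt{\log(2+i/M)}\Big)\quad\text{for all }i .
\end{equation}
\end{lemma}

\begin{proof}
Start with $y=0$. Given $y\in[-1,1]^m$, let $S=\{j:|y_j|<1\}$ and $l=|S|$, and stop if $l=0$. Otherwise let $K$ be the set of $x\in\R^S$ such that $\mathcal N(x)\le2\sqrt l$ and
$$|\langle v_i,x\rangle|\le2\sqrt{\min(s_i,l)\log(2+i/l)}\quad\text{for all }i .$$
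The $i$-th strip has Gaussian measure at least $1-(2+i/l)^{-2}$. By the \v Sid\'ak--Khatri inequality,
$$\gamma(K)\ge\frac12\exp\Big(-2\sum_{i\ge1}(2+i/l)^{-2}\Big)\ge\frac12e^{-l}\ge e^{-2l}.$$
Apply Lemma \ref{lem:RR} in $\R^S$ with $H=\{x:\langle v_i,x\rangle=0\text{ for }i\le l/4\}$, replace $y$ by $y+x$, and repeat. Each step at least halves $l$, so we end with a vector of signs $\eps$. Summing a geometric series gives $\mathcal N(\eps)\lesssim\sqrt M$.

Only the steps with $l<4i$ contribute to $\langle v_i,\eps\rangle$. Each of them contributes $\lesssim\sqrt{l\log(2+i/l)}\lesssim(il)^{1/4}$, which gives the first bound in \eqref{eq:spencer}. For the second bound, note that
$$\min(s_i,l)\le(s_il)^{1/2},\qquad\log(2+i/l)\lesssim(M/l)^{1/4}\log(2+i/M).$$
Hence each step contributes $\lesssim s_i^{1/4}(lM)^{1/8}\sqrt{\log(2+i/M)}$, and we again sum a geometric series.
\end{proof}

In the next two lemmas we fix an integer $p\ge2d+4$. No implied constant depends on $p$.

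\begin{definition}
A \emph{packet} with parameters $R\ge1$ and $b\ge0$ is a non-empty list $\varphi_1,\dots,\varphi_m$ of trigonometric polynomials on $\T^d$ of degree at most $R$ with $\norm{\varphi_i}_\infty\le b$. Its \emph{size} is
$$\tau=b\,\big(m+e^{-p}R^d\big)^{1/2}.$$
\end{definition}

We first show that a packet can be signed so that its sum is small wherever a given weight is small.

\begin{lemma}\label{lem:packet}
There is $A=A(d)$ with the following property. Let $\varphi_1,\dots,\varphi_m$ be a packet with parameters $R,b$ and size $\tau>0$. Let $\nu$ be a probability measure on $\T^d$, and let $u$ be a trigonometric polynomial of degree at most $2R$ with
$$0<u\le1,\qquad\int_{\T^d}u^{-p}\,dx\le e^p .$$
Then there are signs $\eps_i$ such that
\begin{equation}\label{eq:prefix}
\max_{j\le m}\Big\|\sum_{i\le j}\eps_i\varphi_i\Big\|_\infty\le A\sqrt p\,\tau,
\end{equation}
and $f=\sum_{i\le m}\eps_i\varphi_i$ satisfies
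\begin{equation}\label{eq:weighted}
\frac{|f|}{u}\le A\sqrt p\,\tau,\qquad\quad\int_{\T^d}\exp\Big(\frac{|f|^2}{A^2\tau^2u^2}\Big)\,d\nu\le2 .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $b=1$. Put $M=\tau^2$, so that $m\le M$ and $R^d\le e^pM$. We apply Lemma \ref{lem:spencer} to a seminorm and two lists of vectors.

\emph{The seminorm.} Consider the Orlicz norm
$$\norm{h}_\nu=\inf\Big\{t>0:\int e^{|h|^2/t^2}d\nu\le2\Big\}$$
and put $\mathcal N(y)=\norm{\sum y_i\varphi_i}_\nu$. Let $y$ be a standard Gaussian vector in $\R^S$ and $Z=\sum_{i\in S}y_i\varphi_i$. For fixed $x$, the variable $Z(x)$ is a centered Gaussian vector in $\R^2$. The eigenvalues $\lambda_1,\lambda_2$ of its covariance have sum at most $|S|$, so
$$\mathbb E\exp\frac{|Z(x)|^2}{4|S|}=\prod_{j=1}^2\Big(1-\frac{\lambda_j}{2|S|}\Big)^{-1/2}\le\sqrt2 .$$
By Markov's inequality, $\int(e^{|Z|^2/(4|S|)}-1)\,d\nu>1$ with probability at most $\sqrt2-1$. This proves \eqref{eq:seminorm}.

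\emph{The first list.} Let $G$ be a $(4\pi R)^{-1}$-net in $\T^d$ with $|G|\lesssim R^d$. Then $\norm{T}_\infty\le2\max_G|T|$ for every $T$ of degree at most $R$. Choose the integer $h$ with $2^{h-1}<m\le2^h$. For $0\le s\le h$, divide $\{1,\dots,m\}$ into consecutive intervals of length $2^{h-s}$, the last one possibly shorter. We call these the intervals of level $s$. There are at most $2^s$ of them, each with at most $2^{1-s}M$ elements.

List the real and imaginary parts of the vectors $(\varphi_i(x)\one_I(i))_{i\le m}$, where $x\in G$ and $I$ is such an interval, in order of increasing level. The vectors of level $s$ have indices $\lesssim2^se^pM$.

\emph{The second list.} For $j\ge10$ put $r_j=2^{-j}/(4\pi R\sqrt p)$, and let $Y_j$ be a maximal $r_j$-separated subset of $\{u\le2^{-j}\}$. Only finitely many $Y_j$ are non-empty. The open balls of radius $r_j/2$ centered in $Y_j$ are disjoint. By Bernstein's inequality they lie in $\{u\le2^{1-j}\}$, a set of measure at most $(e2^{1-j})^p$. Since $e^22^{1-j}\le2^{-1-j/2}$ and $p\ge2d+4$, we get
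$$|Y_j|\lesssim p^{d/2}2^{jd}\,e^pM\,(e2^{1-j})^p\le p^{d/2}2^{-p}\,2^{j(d-p/2)}M\lesssim4^{-j}M .$$
List the real and imaginary parts of $(\varphi_i(x))_{i\le m}$, $x\in Y_j$, in order of \emph{decreasing} $j$. The vectors coming from $Y_j$ have indices $\lesssim4^{-j}M$.

\emph{Conclusion.} Interlace the two lists, which at most doubles each index, and let $\eps$ be given by Lemma \ref{lem:spencer}. By the second bound in \eqref{eq:spencer}, each interval $I$ of level $s$ satisfies
$$\Big\|\sum_{i\in I}\eps_i\varphi_i\Big\|_\infty\lesssim2^{-s/4}\sqrt{p+s}\;\tau .$$
An initial segment of $\{1,\dots,m\}$ is a disjoint union of intervals of distinct levels. Summing over $s$ gives \eqref{eq:prefix}.

By the first bound in \eqref{eq:spencer}, $|f|\lesssim2^{-j}\tau$ on $Y_j$. If $2^{-j-1}<u(x)\le2^{-j}$ with $j\ge10$, then $x$ is within distance $r_j$ of $Y_j$. Hence
$$|f(x)|\lesssim2^{-j}\tau+Rr_j\norm{f}_\infty\lesssim\tau u(x).$$
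Therefore $|f|/u\le2^{10}|f|+C\tau$ everywhere. Since $\norm{f}_\infty\lesssim\sqrt p\,\tau$ and $\norm{f}_\nu\lesssim\tau$, both estimates in \eqref{eq:weighted} follow.
\end{proof}

The next lemma is the main step. It says that the sizes of successive packets add in $\ell^2$.

\begin{lemma}\label{lem:barrier}
Consider a finite or infinite sequence of packets with parameters $R_1\le R_2\le\cdots$ and sizes $\tau_j$, where $T^2=\sum_j\tau_j^2<\infty$. Then the packets can be signed so that each of them satisfies \eqref{eq:prefix}, the series $\sum_jf_j$ of their signed sums converges uniformly, and
$$\sup_j\norm{f_1+\dots+f_j}_\infty\lesssim\sqrt p\;T .$$
\end{lemma}

\begin{proof}
Packets of size zero may be discarded. An infinite sequence can be cut into consecutive finite groups such that $\sum\tau_j^2\le4^{-i}T^2$ in the $i$-th group, $i\ge0$. So it suffices to treat finitely many packets. By homogeneity we assume that
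$$A^2T^2=\frac1{36p}.$$
Put $\kappa_j=A\tau_j$ and $F_j=f_1+\dots+f_j$. We choose the signs inductively so that
\begin{equation}\label{eq:induction}
\norm{F_j}_\infty<1,\qquad\Phi_j:=\int_{\T^d}(1-|F_j|^2)^{-p}\,dx\le\exp\Big(11p^2\sum_{i\le j}\kappa_i^2\Big).
\end{equation}
This proves the lemma, because $1=6A\sqrt p\,T$.

For $F_0=0$ we have $\Phi_0=1$. Suppose that \eqref{eq:induction} holds for $j-1$. Then $u=1-|F_{j-1}|^2$ has degree at most $2R_j$, and $\Phi_{j-1}\le e^p$. Apply Lemma \ref{lem:packet} to the $j$-th packet, with this $u$ and with
$$d\nu=\Phi_{j-1}^{-1}\,u^{-p}\,dx .$$
Let $f$ be the resulting sum and $w=|f|/u$. Then
$$w\le\tfrac16,\qquad\int e^{w^2/\kappa_j^2}\,d\nu\le2 .$$
We will take $f_j=f$ or $f_j=-f$. Both choices satisfy \eqref{eq:prefix}.

Put $\xi=2\operatorname{Re}(\overline{F_{j-1}}f)/u$, so that $|\xi|\le2w$. We have
$$1-|F_{j-1}\pm f|^2=u\,(1-t_\pm),\qquad t_\pm=\pm\xi+uw^2,\qquad|t_\pm|\le3w\le\tfrac12 .$$
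In particular, $|F_{j-1}\pm f|<1$ everywhere. Since $-\log(1-t)\le t+t^2$ for $|t|\le\frac12$, we also have $(1-t_\pm)^{-p}\le\exp(\pm p\xi+10pw^2)$. Averaging over the two choices, we find one for which
$$\frac{\Phi_j}{\Phi_{j-1}}\le\int\cosh(2pw)\,e^{10pw^2}d\nu\le\Big(\int\cosh(4pw)\,d\nu\Big)^{\frac12}\Big(\int e^{20pw^2}d\nu\Big)^{\frac12}.$$
For the first integral we use $\int w^{2k}d\nu\le k!\,\kappa_j^{2k}$ and $(2k)!\ge2^k(k!)^2$ to get
$$\int\cosh(4pw)\,d\nu\le\sum_{k\ge0}\frac{(4p\kappa_j)^{2k}}{2^kk!}=e^{8p^2\kappa_j^2}.$$
Since $20p\kappa_j^2\le1$, Jensen's inequality bounds the second integral by $2^{20p\kappa_j^2}$. Thus $\Phi_j\le e^{11p^2\kappa_j^2}\Phi_{j-1}$, and \eqref{eq:induction} holds for $j$.
\end{proof}

The remaining two lemmas are needed only for the sharpness statements, and in them $d=1$. The first shows that a small ball in $L^1$ produces few patterns of moduli.

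\begin{lemma}\label{lem:count}
There is an absolute constant $c_0>0$ with the following property. Let $q,M\in\N$, $m=qM$ and $J=\{M,\dots,2M-1\}$. Fix polynomials $P_1^0,\dots,P_q^0$ with spectra in $J$. Consider the sets $B\subset\{1,\dots,q\}\times J$ for which there are polynomials $P_1,\dots,P_q$ with spectra in $J$ such that
$$\sum_{l=1}^q\norm{P_l-P_l^0}_1\le c_0q\sqrt M$$
and $|\widehat{P_l}(n)|=\one_B(l,n)$ for all but at most $c_0m$ pairs $(l,n)$. There are at most $2^{m/2}$ such sets.

In particular, there is $B_M\subset J$ such that $|\widehat P|=\one_{B_M}$ implies $\norm{P}_1>c_0\sqrt M$.
\end{lemma}

\begin{proof}
For $0<\theta<1$, the number of $z\in\Z^{2m}$ with $\norm{z}_1\le\theta m$ is at most
$$\theta^{-\theta m}\sum_{z\in\Z^{2m}}\theta^{\norm{z}_1}=\theta^{-\theta m}\Big(\frac{1+\theta}{1-\theta}\Big)^{2m}.$$
Fix $\theta$ so small that this is at most $2^{m/4}$ for all $m$, and put $c_0=\theta/82$.

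To each of the sets $B$ attach the vector
$$v=\big(M^{-1/2}(P_l-P_l^0)(j/M)\big)_{1\le l\le q,\ 0\le j<M}\in\mathbb C^m=\R^{2m}.$$
The map from the coefficients of the $P_l-P_l^0$ to $v$ is an $\ell^2$ isometry. If $\spec(P)\subset J$, then Bernstein's inequality in $L^1$ gives
$$\frac1M\sum_{0\le j<M}|P(j/M)|\le\norm{P}_1+\frac1M\norm{P'}_1\le(1+4\pi)\norm{P}_1 .$$
Hence $\norm{v}_1\le20c_0m$ in $\R^{2m}$. Rounding the coordinates of $v$ towards zero gives $z\in\Z^{2m}$ with $\norm{z}_1\le20c_0m$ and $\norm{v-z}_2^2\le20c_0m$. There are at most $2^{m/4}$ possible vectors $z$.

If $B$ and $B'$ lead to the same $z$, then $\norm{v-v'}_2^2\le80c_0m$, and so $|B\triangle B'|\le82c_0m=\theta m$. By the same count, each $z$ arises from at most $2^{m/4}$ sets. The last assertion is the case $q=1$, $P_1^0=0$.
\end{proof}

The last lemma contains a Riesz product estimate and a special case of a classical inequality of Hardy and Littlewood. We include the proofs.

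\begin{lemma}\label{lem:riesz}
\textnormal{(1)} Let $L=4^{q+1}$ and let $P_1,\dots,P_q$ be trigonometric polynomials. If $\sum_{l=1}^qe_{4^l}(x)P_l(Lx)=\phi(x)+\psi(x)$, then
$$\sum_{l=1}^q\norm{P_l}_1\le2\norm{\phi}_\infty+2^{q+1}\norm{\psi}_2 .$$

\textnormal{(2)} If $P=\sum_{k\ge1}P^{(k)}$ is a finite sum with $\spec(P^{(k)})\subset[4^k,2\cdot4^k)$, then $\sum_k\|P^{(k)}\|_1^2\lesssim\norm{P}_1^2$.
\end{lemma}

\begin{proof}
(1) Write $P_l=\zeta_l|P_l|$ with $|\zeta_l|=1$, and set
$$\Pi(x)=\prod_{l=1}^q\Big(1+\operatorname{Re}\big(\zeta_l(Lx)e_{4^l}(x)\big)\Big),\qquad0\le\Pi\le2^q .$$
The numbers $\sum_l\eta_l4^l$ with $\eta_l\in\{0,\pm1\}$ are distinct modulo $L$. Also, $e_n$ is orthogonal to all functions of $Lx$ unless $L$ divides $n$. Expanding the product therefore gives $\int\Pi=1$ and $\int(\phi+\psi)\Pi=\frac12\sum_l\norm{P_l}_1$, and the estimate follows.

(2) Factor $P=\phi\psi$ with $\phi,\psi\in H^2$ and $\norm{\phi}_2^2=\norm{\psi}_2^2=\norm{P}_1$. Write $\phi_I$ for the part of $\phi$ with spectrum in $I$. Let $M=4^k$ and $I=(M/4,4M)$. The operator $W=V_{2M}-V_{M/2}$ satisfies $WP=P^{(k)}$, and it annihilates the non-negative frequencies outside $(M/2,4M)$. Hence
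$$P^{(k)}=W\big(\phi_I\psi+\phi_{[0,M/4]}\psi_I\big),\qquad\|P^{(k)}\|_1\le6\norm{P}_1^{1/2}\big(\norm{\phi_I}_2+\norm{\psi_I}_2\big).$$
Each integer lies in at most two of the intervals $I$, so it remains to square and sum over $k$.
\end{proof}

\medskip

\section{Proofs of Theorems \ref{th:main}, \ref{th:signs} and \ref{th:equality}}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $p=2d+4+\lceil3\lambda^2\rceil$ and
$$b_k=\max_{n\in Q_k}|a_n|,\qquad\beta_k=b_k|Q_k|^{1/2},\qquad\sigma_k^2=\sum_{n\in Q_k}|a_n|^2 .$$
We ignore the blocks with $b_k=0$.

First, we cut each $Q_k$ into at most $2p$ consecutive \emph{segments}. For $1\le i<p$, mark the point where the running sum of $|a_n|^2$ over $Q_k$ first exceeds $i\sigma_k^2/p$. The segments are the marked points and the maximal runs of unmarked points. Thus a segment $S$ is either a single point or satisfies $\sum_{n\in S}|a_n|^2\le\sigma_k^2/p$.

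Second, we divide the terms $a_ne_n$, $n\in S$, into at most $p+1$ packets, keeping their order. For $0\le s<p$, the $s$-th packet consists of the terms with $2^{-s-1}b_k<|a_n|\le2^{-s}b_k$. The $p$-th packet consists of the remaining terms, and empty packets are omitted. The parameters of the $s$-th packet are $R=2^k$ and $b=2^{-s}b_k$. Since $|Q_k|\approx2^{kd}$, the sizes of the packets of $S$ satisfy
\begin{equation}\label{eq:segment2}
\sum_{\text{packets of }S}\tau^2\lesssim\sum_{n\in S}|a_n|^2+e^{-p}\beta_k^2 .
\end{equation}
It follows that
\begin{equation}\label{eq:segment1}
\sum_{\text{packets of }S}\tau\lesssim\sigma_k+\sqrt p\,e^{-p/2}\beta_k .
\end{equation}
Indeed, a single point gives only one packet, and for the other segments we use the Cauchy--Schwarz inequality.

Finally, list all the packets segment by segment and apply Lemma \ref{lem:barrier}. By \eqref{eq:segment2},
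$$T^2\lesssim\norm{a}_2^2+pe^{-p}\norm{a}_*^2 .$$
A partial sum of $\sum\eps_na_ne_n$ which ends in a segment $S\subset Q_k$ equals a partial sum of $\sum_jf_j$ plus initial parts of the packets of $S$. By \eqref{eq:prefix} and \eqref{eq:segment1}, these initial parts contribute $\lesssim\sqrt p\,\sigma_k+pe^{-p/2}\beta_k$, which tends to zero as $k\to\infty$. Hence the series converges uniformly, and
$$\norm{f}_U\lesssim\sqrt p\,\norm{a}_2+pe^{-p/2}\norm{a}_* .$$
Since $\sqrt p\lesssim\lambda$ and $pe^{-p/2}\lesssim e^{-p/3}\le e^{-\lambda^2}$, we obtain \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:signs}]
We begin with (1)$\implies$(2) and \eqref{eq:tails}. If $a$ is supported on $\N$ and $|a_n|\le\rho_n$, then monotonicity gives
\begin{equation}\label{eq:monotone}
\norm{a}_*^2\le\sum_{k\ge1}2^k\rho_{2^{k-1}}^2\le4\sum_{n\ge1}\rho_n^2 .
\end{equation}
Let $r_N=(\sum_{n\ge N}\rho_n^2)^{1/2}$. The non-empty sets $I_j=\{N:2^{-j-1}<r_N\le2^{-j}\}$, $j\in\Z$, are consecutive finite intervals which cover $\N$. Shift $I_j$ so that it starts at $1$. This multiplies the corresponding sums by a character and does not change their moduli. The shifted coefficients have a non-increasing majorant with $\ell^2$ norm at most $2^{-j}$. By \eqref{eq:monotone} and Theorem \ref{th:main}, there are signs on $I_j$ such that
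$$\Big\|\sum_{n\in I}\eps_na_ne_n\Big\|_\infty\lesssim2^{-j}\quad\text{for every interval }I\subset I_j .$$
Summing over $j$ gives uniform convergence and \eqref{eq:tails}.

The implication (2)$\implies$(3) is clear. To prove (3)$\implies$(1), suppose that $\sum\rho_n^2=\infty$. We construct $a$ in finite groups indexed by $q=4,4^2,4^3,\dots$. Given $q$, let $L=4^{q+1}$. By monotonicity, $\sum_k4^k\rho_{2L4^k}^2=\infty$. So we can choose finitely many indices $k$, all as large as we wish, and numbers $b_k$ with
$$0\le b_k\le\rho_{2L4^k},\qquad\sum_k4^kb_k^2=q^{-3/2}.$$
Using the sets $B_M$ of Lemma \ref{lem:count}, define
$$a_{4^l+Ln}=b_k,\qquad1\le l\le q,\quad n\in B_{4^k}.$$
We arrange that each group starts beyond twice the largest frequency of the previous one, and we put $a_n=0$ for all other $n$. Then $a_n\le\rho_n$. The group $q$ contributes at most $q^{-1/2}$ to $\sum a_n^2$, so $a\in\ell^2$.

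Suppose that $f\in H^\infty$ and $|\widehat f(n)|=a_n$ for $n\ge1$. For $q>4$, the part of the Fourier series of $f$ belonging to the group $q$ is a difference of two de la Vall\'ee-Poussin means. Hence it is bounded by $6\norm{f}_\infty$. It has the form $\sum_{l=1}^qe_{4^l}(x)P_l(Lx)$ with $|\widehat{P_l}|=\sum_kb_k\one_{B_{4^k}}$. By Lemma \ref{lem:riesz} and the choice of $B_{4^k}$,
$$\norm{f}_\infty\gtrsim\sum_{l=1}^q\norm{P_l}_1\gtrsim q\Big(\sum_k4^kb_k^2\Big)^{1/2}=q^{1/4}.$$
This is impossible for large $q$, so (3) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:equality}]
(1) By Theorem \ref{th:kkdl}, it suffices to prove the precise form of the statement. We will thin out the spectrum of $g$ and then fill the vacated frequencies with $\pm a_n$.

Let $c_n=\widehat g(n)$ and $\sigma_k^2=\sum_{n\in Q_k}|c_n|^2$, and fix $\eta>0$. Choose positive integers $t_k\to\infty$, and then $k_0$, such that
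$$\sum_{k\ge k_0}16^{t_k}\sigma_k^2\le\eta^2 .$$
For $k\ge k_0$ put
$$b_k=2^{t_k/2}\sigma_k|Q_k|^{-1/2},\qquad D_k^0=\{n\in Q_k:|c_n|\le b_k\}.$$
By Chebyshev's inequality, $|Q_k\setminus D_k^0|\le2^{-t_k}|Q_k|$.

We define sets $D_k^0\supset D_k^1\supset\dots\supset D_k^{t_k}$ by successive halving. At step $s\ge1$, consider all $k\ge k_0$ with $t_k\ge s$. Divide $D_k^{s-1}$ into consecutive pairs $\{n,n'\}$ and possibly one last point $n''$. The polynomials
$$2^{s-1}(c_ne_n-c_{n'}e_{n'})\qquad\text{and}\qquad2^{s-1}c_{n''}e_{n''}$$
form a packet with parameters $R=2^k$ and $b=2^sb_k$, unless $D_k^{s-1}$ is empty. With $p=2d+4$, its size is
$$\lesssim2^{s+t_k/2}\sigma_k\le2^{-s/2}4^{t_k}\sigma_k .$$
Lemma \ref{lem:barrier} now gives signs $\eps_n^s$, opposite on each pair, such that
$$h_s=2^{s-1}\sum_{k}\sum_{n\in D_k^{s-1}}\eps_n^sc_ne_n\in U,\qquad\norm{h_s}_U\lesssim2^{-s/2}\eta .$$
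Here a partial sum which splits a pair contains one extra term, and this term is bounded by the size of its packet. Set $D_k^s=\{n\in D_k^{s-1}:\eps_n^s=1\}$, so that $|D_k^s|\le\lceil|D_k^{s-1}|/2\rceil$. By induction, the coefficients of $g+h_1+\dots+h_s$ equal $2^sc_n$ on $D_k^s$ and vanish on $D_k^0\setminus D_k^s$.

Let $Z=\bigcup_{k\ge k_0}(D_k^0\setminus D_k^{t_k})$ and $E=\Z^d\setminus Z$. For $k\ge k_0$ we have $|E\cap Q_k|\le2^{1-t_k}|Q_k|+1$, so $E$ has density zero. The coefficients of $g+\sum_{s\ge1}h_s$ vanish on $Z$ and are positive integer multiples of $c_n$ on $E$. Since $|a_n|\le|c_n|\le b_k$ on $D_k^0$, we have $\norm{a\one_Z}_*\le\eta$. Theorem \ref{th:main} gives $h_0=\sum_{n\in Z}\eps_na_ne_n\in U$ with $\norm{h_0}_U\lesssim\eta$. The function
$$f=g+\sum_{s\ge0}h_s$$
has the required coefficients and spectrum, and $\norm{f-g}_U\lesssim\eta$.

\smallskip
(2) For $q,M\in\N$ put $L=4^{q+1}$, $m=qM$, $N=4LM$, and
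$$\Lambda=\{4^l+Ln:1\le l\le q,\ M\le n<2M\}\subset(LM,2LM).$$
Call a set $B\subset\Lambda$ \emph{attainable} if there is a polynomial $h$ of degree at most $N$ such that $\norm{h}_\infty\le q^{1/3}\sqrt m$ and $|\widehat h|=\one_B$ at all but at most $\delta(N)N$ integers. We claim that some $B\subset\Lambda$ is not attainable, provided that $6q^{-1/6}\le c_0$ and $M$ is large in terms of $q$.

Choose such an $h$ for each attainable set. Write $h=h'+h''$, where $h'$ is the part with spectrum in $\Lambda$. Then $h''$ has at most $\delta(N)N$ non-zero coefficients, and $\norm{h''}_2\le q^{1/3}\sqrt m$. By the volume bound for coverings of a Euclidean ball, the polynomials $h''$ fall into at most
$$\binom{2N+1}{\lfloor\delta(N)N\rfloor}\big(1+2^{q+2}q^{1/3}\big)^{2\delta(N)N}$$
classes of $L^2$ diameter at most $2^{-q}\sqrt m$. For fixed $q$, this number is $e^{o(N)}$ as $M\to\infty$, while $N/m$ is constant. So for large $M$ there are fewer than $2^{m/2}$ classes, and also $\delta(N)N\le c_0m$.

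Fix $h_0$ in one class. For any $h$ in the same class, write
$$h'(x)=\sum_{l=1}^qe_{4^l}(x)P_l(Lx),\qquad h_0'(x)=\sum_{l=1}^qe_{4^l}(x)P_l^0(Lx).$$
Applying Lemma \ref{lem:riesz}(1) to $h'-h_0'=(h-h_0)-(h''-h_0'')$, we obtain
$$\sum_{l=1}^q\norm{P_l-P_l^0}_1\le6q^{1/3}\sqrt m\le c_0q\sqrt M .$$
By Lemma \ref{lem:count}, each class accounts for at most $2^{m/2}$ sets. Hence fewer than $2^m$ sets are attainable, which proves the claim.

Now let $q$ run over the large powers of $4$. Choose $M=M_q$ growing so fast that the intervals $(LM/2,4LM)$ are disjoint, and choose a non-attainable set $B$ for each $q$. Put $a_n=q^{-1/4}m^{-1/2}$ on this set, and $a_n=0$ outside the union of these sets. Then $a\in\ell^2$. Given $f\in L^\infty$, consider
$$h=q^{1/4}\sqrt m\,(V_{2LM}-V_{LM/2})f .$$
It has degree at most $N$, and $\norm{h}_\infty\le6q^{1/4}\sqrt m\norm{f}_\infty\le q^{1/3}\sqrt m$ for large $q$. Moreover, $|\widehat h(n)|=\one_B(n)$ whenever $|n|>N$ or $|\widehat f(n)|=a_n$. Since $B$ is not attainable, $|\widehat f(n)|\ne a_n$ for more than $\delta(N)N$ integers $|n|\le N$.
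\end{proof}

\medskip

\section{Choice of signs and moduli of smoothness}\label{sec:smooth}

For $r\in\N$ and an integer $l\ge0$, let
$$\omega_r(D^lf,t)_q=\sup_{|h|\le t}\|\Delta_h^rf^{(l)}\|_q,$$
where $\Delta_h^r$ is the $r$-th difference with step $h$. Saucedo and Tikhonov \cite{ST} proved that the coefficients of any $g\in W^{l,2}$ are majorized by those of some $f\in C^l$ with $\omega_r(D^lf,t)_\infty\approx\omega_r(D^lg,t)_2$. We show that, when the moduli of the coefficients are monotone, such an $f$ can be obtained from $g$ by changing signs. The proof combines Theorem \ref{th:main} with the discretization used in \cite{ST}, which is due to Oskolkov.

\begin{theorem}\label{th:smooth}
Let $g=\sum_{n\ge1}a_ne_n\in W^{l,2}(\T)$, where $(|a_n|)$ is non-increasing, and let $r\in\N$. Then there are $\eps_n=\pm1$ such that $f=\sum_{n\ge1}\eps_na_ne_n$ belongs to $C^l(\T)$ and
$$\omega_r(D^lf,t)_\infty\approx\omega_r(D^lg,t)_2,\qquad0<t\le1 .$$
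\end{theorem}

\begin{proof}
Assume that $g\ne0$. Put $c_n=n^la_n$ and
$$\omega_N^2=\sum_{n\ge1}|c_n|^2\min(1,n/N)^{2r}.$$
Then $\omega_N\searrow0$ and $N^r\omega_N$ is non-decreasing. It is a standard consequence of Parseval's identity that $\omega_N\approx\omega_r(D^lg,1/N)_2$. A change of signs preserves the $L^2$ moduli, so it suffices to achieve $f\in C^l$ and $\omega_r(D^lf,1/N)_\infty\lesssim\omega_N$ for all $N$.

Let $\mu_1=1$, and let $\mu_{j+1}$ be the least $N$ such that
$$\omega_N\le\tfrac12\omega_{\mu_j}\quad\text{and}\quad N^r\omega_N\ge2\mu_j^r\omega_{\mu_j}.$$
If there is no such $N$, put $\mu_{j+1}=\infty$ and stop. By monotonicity, one of these two inequalities fails on all of $I_j=[\mu_j,\mu_{j+1})$. Comparing each dyadic block with the preceding one, as in \eqref{eq:monotone}, we also have
$$\norm{(n^sc_n\one_{I_j}(n))_n}_*^2\lesssim\sum_{\mu_j/4<n<\mu_{j+1}}n^{2s}|c_n|^2,\qquad s\in\{0,r\}.$$

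If the first inequality fails on $I_j$, then $\omega_N\approx\omega_{\mu_j}$ there, and the right-hand side with $s=0$ is $\lesssim\omega_{\mu_j}^2$. In this case we choose the signs on $I_j$ by applying Theorem \ref{th:main} to $(c_n\one_{I_j}(n))$. Otherwise $N^r\omega_N\approx\mu_j^r\omega_{\mu_j}$ on $I_j$, and the right-hand side with $s=r$ is $\lesssim\mu_j^{2r}\omega_{\mu_j}^2$. Then we apply Theorem \ref{th:main} to $(n^rc_n\one_{I_j}(n))$.

In both cases we control the sums over all subintervals of $I_j$. Abel summation with the monotone factors $n^r$ or $n^{-r}$ then gives, for $N\le N'$ in $I_j$,
$$\Big\|\sum_{n=N}^{N'}\eps_nc_ne_n\Big\|_\infty\lesssim\omega_N,\qquad\Big\|\sum_{n=\mu_j}^{N}\eps_nn^rc_ne_n\Big\|_\infty\lesssim N^r\omega_N .$$
The sequence $\omega_{\mu_j}$ decreases geometrically and $\mu_j^r\omega_{\mu_j}$ increases geometrically. Summing over $j$, we see that $\sum\eps_nc_ne_n$ converges uniformly, so that $f\in C^l$, and that
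$$\omega_r(D^lf,1/N)_\infty\lesssim\Big\|\sum_{n>N}\eps_nc_ne_n\Big\|_\infty+N^{-r}\Big\|\sum_{n\le N}\eps_nn^rc_ne_n\Big\|_\infty\lesssim\omega_N .$$
This completes the proof.
\end{proof}

\medskip

\end{document}
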